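\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb, enumitem}

\allowdisplaybreaks

\newcommand \br{\mathbb{R}}
\newcommand \bc{\mathbb{C}}
\newcommand \Span{\operatorname{Span}}
\newcommand \id{\operatorname{id}}
\newcommand \Tr{\operatorname{Tr}}
\newcommand \Ric{\operatorname{Ric}}
\renewcommand \Re{\operatorname{Re}}
\renewcommand \Im{\operatorname{Im}}
\newcommand \<{\langle}
\renewcommand \>{\rangle}
\newcommand \ve{\varepsilon}
\newcommand \mS{\mathcal{S}}
\newcommand \mB{\mathcal{B}}
\newcommand \mD{\mathcal{D}}
\newcommand \mH{\mathcal{H}}
\newcommand \mL{\mathcal{L}}
\newcommand \mV{\mathcal{V}}
\newcommand \gv{\mathfrak{v}}
\newcommand \gz{\mathfrak{z}}
\newcommand \gn{\mathfrak{n}}
\newcommand \gs{\mathfrak{s}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\theoremstyle{remark}
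\newtheorem{remark}{Remark}

\begin{document}

\title{Seven-dimensional and curvature homogeneous harmonic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The main open question about harmonic manifolds is whether all of them are locally homogeneous. We prove that this is so for complete harmonic manifolds of dimension $7$, the first dimension with a non-symmetric example, and for complete curvature homogeneous harmonic manifolds of any dimension.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

A Riemannian manifold is \emph{harmonic} if its volume density in polar coordinates about any point is a function $\theta(r)$ of the radius alone. Flat spaces and rank-one symmetric spaces are harmonic, and the Lichnerowicz conjecture asserted that there are no other examples. Damek and Ricci \cite{DR} disproved it with a family of solvable Lie groups, whose smallest non-symmetric member has dimension $7$. We denote that member by $\mS^7$. The main classification results are collected in the following theorem.

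\begin{theorem}\label{th:known}
Let $M$ be a complete, simply connected harmonic manifold.
\begin{enumerate}[label=\emph{\arabic*.},ref=\arabic*]
  \item If $M$ is compact, it is a rank-one symmetric space \cite{Sz}.
  \item If $\dim M \le 5$, then $M$ is flat or rank-one symmetric \cite[Chapter~6]{Bes}, \cite{Nik}.
  \item If $M$ has no focal points and admits a compact quotient, it is flat or rank-one symmetric \cite{BCG,Kn}.
  \item \label{it:Heber} If $M$ is homogeneous, then up to scaling it is flat, rank-one symmetric, or a Damek-Ricci space \cite{Heb}.
\end{enumerate}
\end{theorem}

It remains to decide whether non-homogeneous harmonic manifolds exist \cite[Question~(C)]{KP}. This also limits results on submanifolds: the classification of Einstein hypersurfaces completed in \cite{KNP} covers only the \emph{known} harmonic manifolds.

In this paper, we prove homogeneity in two settings which contain non-symmetric examples. A manifold is \emph{curvature homogeneous} if its curvature tensors at any two points are related by a linear isometry. This condition, introduced by Singer \cite{Sin}, is in general much weaker than local homogeneity.

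\begin{theorem}\label{th:ch}
For a complete, simply connected harmonic manifold $M$, the following are equivalent.
\begin{enumerate}[label=\emph{(\alph*)},ref=\alph*]
  \item \label{it:a} Up to scaling, $M$ is flat, rank-one symmetric, or a Damek-Ricci space.
  \item \label{it:b} $M$ is curvature homogeneous.
  \item \label{it:c} The eigenvalues of the quadratic form $T \mapsto \|\nabla_T R\|^2$ are constant on $M$.
\end{enumerate}
\end{theorem}

In dimension $7$ no extra assumption is needed.

\begin{theorem}\label{th:seven}
Up to scaling, a complete, simply connected harmonic manifold of dimension $7$ is isometric to $\br^7$, $S^7$, $\br H^7$ or $\mS^7$.
\end{theorem}

Together with \cite[Theorems~1 and~2]{KNP} this gives the following.

\begin{corollary*}
Let $M$ be a complete, simply connected harmonic manifold which is seven-dimensional or curvature homogeneous. If $M$ admits an Einstein hypersurface, then $M$ has constant curvature, or is a quaternionic projective space or the Cayley projective plane.
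\end{corollary*}

The proofs start at infinity. In Section~\ref{s:inf} we show that a noncompact harmonic manifold of non-constant curvature converges to a Damek-Ricci space along an open set of rays, with a convergent expansion of the metric. Theorem~\ref{th:ch} then reduces to linear algebra; for symmetric models this step goes back to \cite{TV}. In dimension $7$, the space of these rays carries a holomorphic contact structure with a Hermitian conformal class, and we show that harmonicity makes it flat to all orders. We do not settle the homogeneity question in general; see Remark~\ref{rem:limit}.

\section{Preliminaries}
\label{s:pre}

\subsection{Harmonic condition}
\label{ss:harm}

In view of Theorem~\ref{th:known}, we assume from now on that $M$ is a complete, simply connected, noncompact, non-flat harmonic manifold, of dimension $n+1$. It has no conjugate points, and it is Einstein, hence real analytic \cite[Chapter~6]{Bes}. We write $K$ for the sectional curvature, and
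\[
R(T_1,T_2,T_3,T_4)=\<R(T_1,T_2)T_3,T_4\>, \quad R_vT=R(T,v)v, \quad R'_vT=(\nabla_vR)(T,v)v.
\]
By Ledger's formulas \cite[Chapter~6]{Bes}, for unit vectors $v$ the quantities
\begin{equation}\label{eq:Ledger}
\Tr R_v, \qquad \Tr R_v^2, \qquad 32 \Tr R_v^3-9\|R'_v\|^2
\end{equation}
are constants determined by $\theta$. We also use the standard fact that a tensor with the symmetries of $\nabla R$ is determined by the polynomial $\<R'_vT,T\>$.

For a unit vector $v$, let $C_v$ and $S_v$ be the Jacobi tensors along the geodesic $\gamma_v$ with $C_v(0)=S_v'(0)=\id$ and $C'_v(0)=S_v(0)=0$. Then $\det S_v(r)=\theta(r)=(-1)^n\theta(-r)$. The symmetric operator $F(v,r)=-S_v(r)^{-1}C_v(r)$ on $v^\perp$ is the covariant derivative of the inner unit normal of the sphere of radius $r$ about $\gamma_v(r)$. We have $\partial_r F=(S_v^tS_v)^{-1}$ and
\begin{equation}\label{eq:det}
\det\bigl(C_v(s)+S_v(s)F(v,r)\bigr)=\theta(s)\det\bigl(F(v,r)-F(v,s)\bigr)=\frac{\theta(r-s)}{\theta(r)}.
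\end{equation}
Nikolayevsky deduced from this identity that the translates of $\theta$ span a finite-dimensional space, so that $\theta$ is an exponential polynomial (\cite[Theorem~2]{Nik}; see also \cite[Section~2]{KP}).

If $\mathcal J=C_v+S_vF$ with $F$ real or complex symmetric, then $\mathcal J'(\ker \mathcal J)=(\operatorname{im} \mathcal J)^\perp$. So the order of a zero of $\det \mathcal J$ is at least $\dim\ker \mathcal J$, with equality exactly when $\operatorname{im}\mathcal J$ is a nondegenerate subspace. In the real case equality always holds.

\subsection{Damek-Ricci spaces}
\label{ss:DR}

We follow the notation of \cite{BTV,KNP}. Let $\gn=\gv\oplus\gz$ be a generalised Heisenberg algebra, so that the operators defined by $\<J_YU,V\>=\<[U,V],Y\>$ satisfy $J_Y^2=-\|Y\|^2\id$. Put $p=\dim\gv$ and $q=\dim \gz$. Let $\gs=\gn\oplus\br A$, where $A$ is a unit vector orthogonal to $\gn$, with $[A,V]=\frac12V$ and $[A,Y]=Y$. Throughout, $U,V\in\gv$ and $X,Y\in\gz$. The Damek-Ricci space $\mS=N\rtimes\br_+$ has the metric
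\[
g^0=a^{-2}da^2+a^{-1}\|dV\|^2+a^{-2}\|\eta\|^2, \qquad \eta=dZ-\tfrac12[V,dV], \quad A=a\partial_a.
\]
It is symmetric exactly when $q=1$, or $(p,q)=(8,7)$, or $q=3$ and the product of the operators $J$ over an orthonormal basis of $\gz$ is $\pm\id$.

Let $R^0$ be its curvature tensor and let $\Gamma_T\in\mathfrak{so}(\gs)$ be covariant differentiation of left-invariant fields along $T$. By \cite[\S\S4.1.6--4.1.8]{BTV},
\begin{gather}
\Gamma_A=0,\qquad \Gamma_{V+Y}A=-\tfrac12V-Y, \qquad R^0(A,Y)U=\tfrac12J_YU, \label{eq:Gamma}\\
\<(R^0)'_{V+Y+sA}T,T\>=3\sum\nolimits_i\<J_{X_i}V,U\>\<J_YJ_{X_i}V,U\>, \label{eq:R'}
\end{gather}
where $U$ is the $\gv$-component of $T$ and $\{X_i\}$ is an orthonormal basis of $\gz\cap Y^\perp$.

The right-hand side of \eqref{eq:R'} equals $4P_Y(U,V,V,U)$ for an algebraic curvature tensor $P_Y$ on $\gv$ which depends linearly on $Y$. Up to symmetries, the only nonzero components of $\nabla R^0$ are
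\begin{equation}\label{eq:nablaR}
\tfrac12(\nabla_YR^0)(U_1,U_2,U_3,U_4)=(\nabla_{U_1}R^0)(Y,U_2,U_3,U_4)=P_Y(U_1,U_2,U_3,U_4),
\end{equation}
since the tensor so defined satisfies the Bianchi identities and \eqref{eq:R'}. For unit $Y$, each summand in \eqref{eq:R'} is a multiple of the imaginary part of the square of a $J_Y$-complex bilinear form. Hence $J_Y$ can be moved from any argument of $P_Y$ to any other.

\begin{lemma}\label{l:null}
Let $\mS$ be non-symmetric and $Y\ne0$. If $P_Y(U,\cdot,\cdot,\cdot)=0$, then $U=0$.
\end{lemma}
\begin{proof}
For skew-symmetric $I,I'$, the curvature tensor with Jacobi form $\<IV,U\>\<I'V,U\>$ acts on $\mathfrak{so}(\gv)$, up to a universal factor, by
\[
E\mapsto \Tr(E^tI)I'+\Tr(E^tI')I+IEI'^t+I'EI^t.
\]
Let $\|Y\|=1$. If $q\ne3$, it follows that $P_Y$ sends $J_{X_1}$ to a nonzero multiple of $(p+6-2q)J_YJ_{X_1}$. If $q=3$, we get $J_YJ_{X_1}(p\id-(\Tr\nu)\nu)$ instead, where $\nu=J_{X_1}J_YJ_{X_2}$ is a symmetric involution. For a Clifford module, $p+6-2q=0$ only if $(p,q)=(8,7)$. So for non-symmetric $\mS$ the image of $P_Y$ contains an invertible operator.
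\end{proof}

For a unit vector $v=V+sA$, the operator $R^0_v$ has eigenvalue $-1$ on $\{J_YV+sY \mid Y\in\gz\}$ and eigenvalue $-\frac14$ on the complement of this space in $v^\perp$ \cite[Theorem~4.2]{BTV}. We call the planes $\Span(V+sA,J_YV+sY)$ \emph{special}. They are critical points of the sectional curvature of $R^0$.

\begin{lemma}\label{l:special}
Let $R$ be an algebraic curvature tensor on $\gs$ with $K\ge-1$ and with the same values of $\Tr R_v$ and $\Tr R_v^2$ as $R^0$. Then $K(\sigma)+1=O(\|R-R^0\|^2)$ for every special plane $\sigma$.
\end{lemma}
\begin{proof}
Let $v=V+sA$ be a unit vector and $E=R_v-R^0_v$. Then $\Tr E=0$ and $2\Tr(R^0_vE)+\|E\|^2=0$. So the restriction of the form $E$ to the $(-1)$-eigenspace of $R_v^0$ has trace $\frac23\|E\|^2$. This restriction is nonnegative, as $K \ge -1$.
\end{proof}

For a symmetric form $k$ on $\gn$, regarded as a left-invariant tensor on $\mS$, and for $w>0$, let $\dot K_{w,k}$ be the first variation of the sectional curvature of $g^0$ in the direction $a^wk$.

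\begin{lemma}\label{l:inv}
Suppose $\dot K_{w,k}$ vanishes on all special planes. Then $k(\gz,\cdot)=0$, and $k=0$ if $w\ne1$.
\end{lemma}
\begin{proof}
On the tangent planes of a totally geodesic surface, $\dot K$ is the first variation of the Gauss curvature of the induced metric. Fix unit vectors $Y$ and $U$. The surface $\{V=0,\ Z\in\br Y\}$ gives
\begin{equation}\label{eq:vert}
w(w-2)\,k(Y,Y)=0.
\end{equation}
Regard $J_Y$ as multiplication by $i$, and consider the disc $V=2\zeta U$, $Z=0$, $a=1-|\zeta|^2$. It is a complex line in a totally geodesic $\bc H^2$. Its tangent planes are special and its metric is $g=4a^{-2}|d\zeta|^2$. For a variation $fg+\Re(u\,d\zeta^2)$ of this metric,
\[
2\dot K=-a^2\partial\bar\partial f+2f+\tfrac14a^2\Re\bar\partial(a^2\bar\partial u).
\]
The restriction of $a^wk$ to the disc is
\[
a^{w-1}\bigl(c_1|d\zeta|^2+\Re(c_2\,d\zeta^2)\bigr)+a^{w-\frac32}\Re(c_3\,d\zeta)\Im(\bar\zeta d\zeta)+c_4\,a^{w-2}\Im(\bar\zeta d\zeta)^2.
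\]
Here $c_1,c_2$ describe $k$ on $\Span(U,J_YU)$, the constant $c_3$ describes $k(Y,\cdot)$ on this plane, and $c_4=4k(Y,Y)$. The rotational modes of $2\dot K$ vanish separately. Modes two and one are
\[
\tfrac14w(w-1)a^{w+1}\Re(c_2\zeta^2) \quad\text{and}\quad -\tfrac14(2w+1)\Im(c_3\zeta)+O(|\zeta|^3).
\]
So $c_3=0$, and $c_2=0$ if $w\ne1$. Mode zero takes the value $\frac14(w+3)c_1-\frac38c_4$ at the origin. By \eqref{eq:vert}, this gives $c_1=c_4=0$ if $w\ne2$. For $w=2$, mode zero equals
\[
\tfrac18a^3\bigl(2c_1(5-9|\zeta|^2)-3c_4(1-5|\zeta|^2)\bigr),
\]
and again $c_1=c_4=0$.
\end{proof}

\section{Geometry at infinity}
\label{s:inf}

\subsection{Analytic continuation}
\label{ss:cont}

Let $\mathcal R$ be the algebra generated by $1$ and the translates of $\theta$. It consists of entire functions and has countable dimension.

\begin{lemma}\label{l:alg}
Let $\mathcal W$ be an analytic submanifold of the unit tangent bundle $SM$. For $v$ in a nonempty open subset of $\mathcal W$, each entry of $F(v,r)$ in an analytic frame satisfies a polynomial equation whose coefficients are finite sums of products of analytic functions of $v$ and elements of $\mathcal R$. Its leading coefficient and discriminant are not identically zero.
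\end{lemma}
\begin{proof}
Fix $v$. The functions $\phi_r=\theta(r-\cdot)$ lie in a finite-dimensional space. Let $\mathcal Z$ be the real Zariski closure of the analytic curve $(\phi_r,F(v,r))$, $r>0$. It is irreducible. By \eqref{eq:det}, each $(\phi,F)\in\mathcal Z$ satisfies $\phi(0)\det(C_v+S_vF)=\phi$. If $\phi=\phi_r$, this determinant vanishes to order $n$ at $r$, which forces $F=F(v,r)$. So the fibre of $\mathcal Z$ over $\phi_r$ is a single point.

At a generic point of the curve, $\mathcal Z$ is nonsingular and the first projection has locally constant rank. Hence this projection preserves the dimension, and the entries of $F(v,\cdot)$ are algebraic over $\mathcal R$.

Let $u$ be an entry and $\{e_i\}$ a basis of $\mathcal R$. By Baire's theorem, one finite family of the functions $e_iu^j$ is linearly dependent for all $v$ in an open set. Cramer's rule gives a relation analytic in $v$ on a smaller open set. A relation of the least degree in $u$ has nonzero discriminant.
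\end{proof}

Thus $F(v,\cdot)$ continues analytically along every path in $\bc$ which avoids a discrete set; we include the zeros of $\theta$ in this set. For a generic $v_0$ in the open subset, the continuation along a fixed path is holomorphic in $v$ near $v_0$.

\begin{proposition}\label{p:period}
The function $\theta$ has a zero on the positive imaginary axis. Scale the metric so that the first such zero is $\pi i$. Then $K\ge-1$, and $\theta$ is a Laurent polynomial in $e^{r/2}$.
\end{proposition}

The curvature bound follows the method of Lempert and Sz\H{o}ke \cite{LS}, combined with Calabi's diastasis \cite{Cal}. The periodicity argument is a complex version of the Allamigeon--Warner description of Blaschke manifolds \cite[Chapter~5]{Bes}.

\begin{proof}
Suppose $\theta(it)\ne0$ for $0<t<\tau$. Fix $v$ and write $F(r)=F(v,r)$. As $F'>0$ on the positive axis, $\Im F>0$ just above it. By \eqref{eq:det},
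\begin{equation}\label{eq:Im}
\det\bigl(F(r)-\overline{F(r)}\bigr)=|\theta(r)|^{-2}\,\theta(2i\Im r).
\end{equation}
So $\Im F>0$ for every branch of $F$ obtained by continuation in the strip $0<\Im r<\tau/2$.

Let $F_1,F_2$ be the values of two such branches at the same point. Then \eqref{eq:det} gives
\[
\det(F_1-\overline{F_2})=\det(F_1-\overline{F_1})=\det(F_2-\overline{F_2}).
\]
In the Siegel upper half-space, $|\det(F_1-\overline{F_2})|^2\ge|\det(F_1-\overline{F_1})\det(F_2-\overline{F_2})|$, with equality only if $F_1=F_2$. This is seen by moving both points to imaginary diagonal matrices by a symplectic transformation. So $F$ is single-valued in the strip, and its isolated singularities are removable because $\Im F>0$.

Put $c=2\pi/\tau$ and $F(r)=f(e^{cr})$. Then $f$ maps the upper half-plane to the Siegel half-space, and Loewner's inequality gives $f'''-\frac32f''f'^{-1}f''\ge0$ on the positive axis. By the Jacobi equation and the chain rule,
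\[
2S_v^{-1}R_{\dot\gamma_v}(S_v^t)^{-1}=F'''-\tfrac32F''F'^{-1}F''\ge-\tfrac12c^2F'.
\]
Hence $K\ge-\pi^2/\tau^2$. If $\tau$ could be arbitrarily large, we would have $K\ge0$. As there are no conjugate points, $M$ would be flat. So a first imaginary zero exists, and after scaling we have $\tau=\pi$ and $K\ge-1$.

Let $l$ be the order of the zero $\pi i$. Near a regular point of $F$ on the line $\Im r=\pi/2$, Harnack's inequality gives $\Im F\ge \delta(\pi/2-\Im r)\id$ for some $\delta>0$. By \eqref{eq:Im}, $\Im F$ has corank $l$ at such a point. Thus $F(s+\pi i)-F(s)$ has corank $l$ on an interval of the line $\Im s=-\pi/2$.

Apply Lemma~\ref{l:alg} with $\mathcal W=SM$, and continue in $s$, inside the strip $-\pi/2<\Im s<0$, to a generic point $s_0>0$. We get a branch $\tilde F(v)$ of $F(v,s_0+\pi i)$ which is holomorphic near $v_0$ in the complexification of $SM$, and $\tilde F(v)-F(v,s_0)$ has corank at least $l$.

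For $r>0$, the vectors with horizontal part $T\perp v$ and vertical part $F(v,r)T$ form an integrable distribution on $SM$. Its leaves are the inner normal bundles of the spheres of radius $r$. Integrability and \eqref{eq:det} persist under analytic continuation. So $\tilde F$ defines a germ of a complex hypersurface $\Sigma$ in the complexification of $M$, whose normal exponential map has Jacobian $\theta(s_0+\pi i-s)/\theta(s_0+\pi i)$ at distance $s$.

At $s=s_0$ this Jacobian has a zero of order $l$, and the corank is at least $l$. By the last paragraph of Section~\ref{ss:harm}, $\Sigma$ is mapped onto a nondegenerate submanifold $\Sigma'$ of codimension $l+1\ge2$. By a dimension count, the velocities of the normal geodesics fill an open subset of the unit normal bundle of $\Sigma'$.

Fix a point of $\Sigma'$. For a unit normal $u$ there, let $j(u,s)=s^l+\dots$ be the Jacobian of the normal exponential map of $\Sigma'$ in polar coordinates. Its Taylor coefficients in $s$ are holomorphic in $u$. For an open set of $u$ it is a fixed multiple of $\theta(\pi i-s)$, and hence it is so on the whole connected quadric of unit normals. As $j(-u,s)=(-1)^lj(u,-s)$, we get $\theta(\pi i-s)=\pm\theta(\pi i+s)$. Therefore $\theta(r+2\pi i)=\pm\theta(r)$, and the exponential polynomial $\theta$ is a Laurent polynomial in $e^{r/2}$.
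\end{proof}

\subsection{Collars}
\label{ss:collar}

We keep the scaling of Proposition~\ref{p:period}. Let $\mB$ be an analytic manifold with a splitting $T\mB=\mH\oplus\mV$ and metrics $g_\mH$, $g_\mV$ on the summands. Suppose that the $\mV$-component of the bracket on $\mH$ makes each $T_b\mB$ a generalised Heisenberg algebra, with $\gv=\mH_b$ and $\gz=\mV_b$. On $\mB\times(0,a_0)$ put
\[
\hat g=a^{-2}da^2+a^{-1}g_\mH+a^{-2}g_\mV.
\]
We take the components of all tensors relative to $a\partial_a$, $a^{1/2}U$, $aY$, where $U\in\mH$ and $Y\in\mV$. This identifies the tangent space at $(b,a)$ with the Damek-Ricci algebra $\gs_b$.

An open subset $\mB\times(0,a_0)$ of $M$ will be called a \emph{collar} if $g=\hat g+k$ on it, where $k(\partial_a,\cdot)=0$, and the components of $k$ are analytic in $(b,a^{1/d})$ for some even $d$ and vanish at $a=0$. In a collar, the components of $R,\nabla R,\dots$ are analytic in $(b,a^{1/d})$, and at $a=0$ they equal those of $R^0,\nabla R^0,\dots$. We shrink $\mB$ and $a_0$ without comment.

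\begin{proposition}\label{p:collar}
If $M$ does not have constant curvature, it contains a collar.
\end{proposition}
\begin{proof}
In polar coordinates about a point $o$, with $a=e^{-r}$, we have $g=a^{-2}da^2+g_a$ and $g_a^{-1}=\partial_rF$. Since $K\ge-1$ and there are no conjugate points, the shape operators of the spheres of radius $r$ have norm at most $\coth r$ (see \cite[Section~3]{KP}). In particular, $\int^\infty g_a^{-1}dr$ converges.

Apply Lemma~\ref{l:alg} to the unit sphere at $o$. By Proposition~\ref{p:period}, the coefficients of the resulting equations are Laurent polynomials in $a^{1/2}$. On a small open set $\mB$ of directions, their leading coefficients and discriminants are powers of $a^{1/2}$ times units. By Puiseux's theorem, $g_a$ is a convergent Laurent series in $t=a^{1/d}$, with finite polar part and with coefficients analytic on $\mB$. After shrinking $\mB$ and increasing $d$, the same holds for a $g_a$-orthonormal frame $E$.

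Let $\mL$ be the module spanned by $E$ over the germs of analytic functions of $(b,t)$. We find a basis of monomials for it, as in Levelt's theory of regular singular points. Let $\Theta$ be the Lie derivative along $a\partial_a$, and write $\Theta E=Em$. The matrix $m+m^t$ is bounded, as the shape operators are. If $m$ had a pole of order $j>0$ in $t$, its leading coefficient $m_0$ would be skew-symmetric, and so not nilpotent. Then $\Theta^NE=t^{-jN}E(m_0^N+O(t))$ would have poles of unbounded order as $N \to \infty$. But $\Theta$ does not increase the order of a pole. Therefore $\Theta\mL\subset\mL$.

The module $\mL$ contains all the vector fields divisible by a high power of $t$. The terms $a^\lambda e(b)$ of a Laurent series are eigenvectors of $\Theta$ with distinct eigenvalues. So $\mL$ contains every term of each of its elements. By Nakayama's lemma it has a basis $E_i=a^{\lambda_i}e_i(b)$. The $e_i$ form a frame on $\mB$, and the Gram matrix of the $E_i$ is analytic in $(b,t)$ and positive definite at $t=0$. The convergence of the integral above gives $\lambda_i>0$.

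Write $[E_i,E_j]=\sum_ka^{\lambda_i+\lambda_j-\lambda_k}c_{ij}^k(b)E_k$, and suppose that the least exponent $\kappa$ which occurs is negative. Let $c$ be the bracket formed by the terms with this exponent. Each operator $c(e_i,\cdot)$ strictly increases $\lambda$, so all products of these operators are traceless. The formula for the scalar curvature in terms of the structure functions then gives $a^{-2\kappa}\operatorname{scal}(g_a)\to-\frac14\|c\|^2$ as $a \to 0$. This contradicts the Gauss equation, by which $\operatorname{scal}(g_a)$ is bounded.

So the structure functions of the frame $a\partial_a,E_1,\dots,E_n$ are analytic in $(b,t)$. At $(b,0)$ they define a completely solvable metric Lie algebra. Its curvature tensor and all the covariant derivatives are the limits of those of $g$. The corresponding simply connected group is therefore harmonic, with density $\theta$. By Theorem~\ref{th:known}\eqref{it:Heber} it is homothetic to a real hyperbolic space or to a Damek-Ricci space. In the first case, $M$ has constant curvature by \eqref{eq:Ledger}.

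In the second case, the homothety is an isometry, since the density $2^p\sinh^p(r/2)\sinh^qr$ of $g^0$ has its first imaginary zero at $\pi i$. Isometric completely solvable groups have isomorphic metric Lie algebras \cite{Ale,GW}. Hence $\lambda_i\in\{\frac12,1\}$, and we take for $\mH$ and $\mV$ the spans of the corresponding $e_i$.
\end{proof}

\section{Proof of Theorem~\ref{th:ch}}
\label{s:ch}

Clearly \eqref{it:a} implies \eqref{it:b} and \eqref{it:c}. For the other implications we may assume that $M$ contains a collar.

Suppose \eqref{it:c} holds. If a limit space $\mS$ of the collar is symmetric, then $\nabla R=0$ and \eqref{it:b} follows. Otherwise, by \eqref{eq:nablaR} and Lemma~\ref{l:null}, the kernel of $T\mapsto\nabla_TR^0$ is $\br A$. So for small $a$, the kernel of $T\mapsto\nabla_TR$ is spanned by a unit vector field $T=a\partial_a+O(a^{1/d})$. Along the trajectories of $-T$, the tensor $R$ is parallel, $a$ decays exponentially, and $b$ moves with speed $O(a^{1/2})$. So on an open set, $R$ is isomorphic to the curvature tensor of a Damek-Ricci space. There are finitely many of these in a given dimension. Hence the polynomial invariants of $R$ are constant on an open set, and by analyticity on $M$. This gives \eqref{it:b}.

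Suppose \eqref{it:b} holds. By Proposition~\ref{p:collar} we can choose a local orthonormal frame in which $R=R^0$, the curvature tensor of a Damek-Ricci space $\mS$ with density $\theta$. By \eqref{eq:Ledger},
\begin{equation}\label{eq:norm}
\|R'_v\|^2=\|(R^0)'_v\|^2 \quad\text{for all } v=V+Y+sA.
\end{equation}
If $\mS$ is symmetric, then $\nabla R=0$ and $M$ is isometric to $\mS$. Assume that $\mS$ is not symmetric.

By \eqref{eq:R'}, the sum of squares in \eqref{eq:norm} is homogeneous of degrees $(4,2,0)$ in $(V,Y,s)$. So $R'_v$ is homogeneous of degrees $(2,1,0)$. From $R'_vv=0$ we then get $R'_vA=0$. Thus $\<R'_vT,T\>$ involves neither the $A$-component of $v$ nor that of $T$. It follows that $\nabla R$ vanishes whenever one of its five arguments is $A$.

Let $\Lambda$ be the connection form of the frame, so that $\nabla_TR=\Lambda_T\cdot R^0$. By \eqref{eq:Gamma}, at each point there is a linear map $Q:\gs\to\gn$ such that $\Lambda'_T=\Lambda_T-\Gamma_{QT}$ annihilates $A$. Both $\Lambda_T\cdot R^0$ and $\Gamma_{QT}\cdot R^0$ vanish when one argument is $A$. So $\Lambda'_T$ annihilates the tensor $R^0(A,\cdot)$. It therefore preserves the eigenspaces $\gv$ and $\gz$ of $R^0_A$, and by \eqref{eq:Gamma} it is a derivation of $\gs$. Hence it annihilates $R^0$ and all its covariant derivatives. In particular,
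\[
\nabla_TR=\nabla_{QT}R^0.
\]

We now determine $Q$, using \eqref{eq:nablaR} and Lemma~\ref{l:null}. As $\nabla_AR=0$, we have $QA=0$. As $R'_V=0$, the restriction of $\nabla R$ to $\gv$ vanishes, and so $Q\gv\subset\gv$. The tensors $\nabla_UR$ have no components with two arguments in $\gz$. So the second Bianchi identity gives $(\nabla_XR)(U_1,U_2,Y,U_3)=0$, whence $Q\gz\subset\gz$.

Fix $Y$ and consider
\[
\Psi(U_1,U_2,U_3,U_4)=P_Y(QU_1,U_2,U_3,U_4)-P_{QY}(U_1,U_2,U_3,U_4).
\]
The second Bianchi identity for $(Y,U_1,U_2)$ says that $\Psi$ is symmetric in $U_1,U_2$. The equation $R'_VY=0$ says that $\Psi(V,V,V,\cdot)=0$, and polarising we get $2\Psi(V,U_3,V,U_4)=-\Psi(V,V,U_3,U_4)$. Moreover, $\Psi$ is skew-symmetric in its last two arguments, and its cyclic sum over the last three vanishes. Therefore
\[
0=\Psi(V,V,U_3,U_4)+\Psi(V,U_3,U_4,V)+\Psi(V,U_4,V,U_3)=2\Psi(V,V,U_3,U_4),
\]
and so $\Psi=0$.

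It follows that both $J_{QY}$ and $J_Y$ can be moved among the last three arguments of $P_{QY}$. The same is then true of $J_X$, where $X$ is the component of $QY$ orthogonal to $Y$. But then
\[
P_{QY}(\cdot,J_XJ_YU_2,U_3,U_4)=P_{QY}(\cdot,U_2,J_XU_3,J_YU_4)=P_{QY}(\cdot,J_YJ_XU_2,U_3,U_4).
\]
As $J_X$ and $J_Y$ anticommute, Lemma~\ref{l:null} forces $X=0$. So $Q$ acts on $\gz$ as a scalar, and since $\Psi=0$, it acts on $\gv$ as the same scalar. By \eqref{eq:norm} this scalar is $\pm1$. Replacing the frame by its negative if necessary, we may assume that it is $1$.

Thus $\Lambda_T-\Gamma_T$ is a skew-symmetric derivation of $\gs$ for every $T$. By induction, all the covariant derivatives of $R$ have the same constant components as those of $R^0$. Both $M$ and $\mS$ are analytic, complete and simply connected, so they are isometric. \qed

\section{Proof of Theorem~\ref{th:seven}}
\label{s:seven}

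Let $\dim M=7$. By Theorem~\ref{th:known} and Proposition~\ref{p:collar} we may assume that $M$ contains a collar. The only six-dimensional generalised Heisenberg algebra is the complex Heisenberg algebra, with $(p,q)=(4,2)$. So the limit space is $\mS=\mS^7$. We will show that $M$ is curvature homogeneous.

\subsection{The contact structure}
\label{ss:contact}

A collar can be modified in two ways. First, $\mV$ may be replaced by any complement to $\mH$, with $g_\mV$ regarded as a metric on $T\mB/\mH$. To leading order, this adds an arbitrary $\mH\mV$-term of order $a^{1/2}$ to $k$.

Second, for an analytic function $\phi$ on $\mB$, we may replace $(g_\mH,g_\mV)$ by $(e^\phi g_\mH,e^{2\phi}g_\mV)$. As in \cite{GL}, we look for $\tilde a=ae^\psi$ with $\|d\log\tilde a\|=1$, that is,
\[
a\partial_a\psi=-1+\sqrt{1-g_a^{-1}(d\psi,d\psi)}, \qquad \psi|_{a=0}=\phi.
\]
As $g_a^{-1}$ is divisible by $a$, this is a Cauchy--Kovalevskaya problem in $(b,a^{1/d})$. The gradient lines of $\tilde a$ define new coordinates $\tilde b=b+O(a)$, and $(\tilde b,\tilde a)$ is the required collar.

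\begin{lemma}\label{l:half}
There is a unique complement $\mV$ such that $g_\mV([U,Y],Y)=0$ for all sections $U$ of $\mH$ and all unit sections $Y$ of $\mV$. For this complement, $k=O(a)$.
\end{lemma}
\begin{proof}
Replacing $Y$ by $Y+\beta Y$, where $\beta:\mV\to\mH$, changes the expression by $\<J_YU,\beta Y\>$. This gives uniqueness.

The curvature tensor of $\hat g$ is $R^0+a^{1/2}W+O(a)$, where $W$ is odd under the reflection $V\mapsto-V$. Suppose $k=a^wk_0(b)+o(a^w)$ with $0<w<1$. For a special plane $\sigma$,
\[
K(\sigma)+1=a^{1/2}W(\sigma)+\dot K_{w,k_0(b)}(\sigma)+o(a^w),
\]
and the second term on the right is a multiple of $a^w$. By Lemma~\ref{l:special}, the left-hand side is $O(a^{2w}+a)$. Passing to a $g$-orthonormal frame does not affect this estimate, as special planes are critical. So $k_0=0$ if $w\ne\frac12$, by Lemma~\ref{l:inv}.

For $w=\frac12$, choose $\mV$ so that $k_0(\mH,\mV)=0$. Then $\dot K$ is even under the reflection, which preserves the set of special planes. So $W(\sigma)$ and $\dot K(\sigma)$ vanish separately. Hence $k_0=0$, and then $k=O(a)$ by the previous paragraph.

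Finally, take $\sigma=\Span(A+U,Y+J_YU)$. The Jacobi operator of $\hat g$ in the direction $A$ is exactly $R^0_A$. So the part of $W(\sigma)$ linear in $U$ is $2W(U,Y,Y,A)$. The level sets of $a$ have principal curvatures $\frac12$ on $\mH$ and $1$ on $\mV$ in the metric $\hat g$. By the Codazzi equation, $2W(U,Y,Y,A)=\pm g_\mV([U,Y],Y)$.
\end{proof}

Choose this complement. Let $\eta_1,\eta_2$ be an orthonormal coframe of $\mV$ which vanishes on $\mH$, and put $\eta=\eta_1+i\eta_2$. Lemma~\ref{l:half} says that $d\eta\equiv-(\omega_1+i\omega_2)$ modulo $\eta$, where $\omega_j=\<J_j\cdot,\cdot\>$. (The obstruction to this is the torsion studied in \cite{CE}.) The form $\omega_1+i\omega_2$ is decomposable, so $\eta\wedge d\eta\ne0$ and $\eta\wedge(d\eta)^2=0$.

By Pfaff's theorem on the complexification of $\mB$, the form $\eta$ is a multiple of $dz-x\,dy$, for complex-valued analytic functions $x,y,z$. They are local coordinates, because $\eta\wedge d\eta\wedge\overline{\eta\wedge d\eta}\ne0$. After rescaling the collar and rotating the coframe, we have $\eta=dz-x\,dy$.

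So $\mB$ is an open subset of the complex Heisenberg group $N$, with exponential coordinates $V=(x,y)$ and $Z=z-\frac12xy$. By the uniqueness in Lemma~\ref{l:half}, $\mV$ is tangent to the cosets of the centre. Therefore
\begin{equation}\label{eq:normal}
g=a^{-2}da^2+a^{-1}h+a^{-2}|\eta|^2+k, \qquad k=O(a).
\end{equation}
Here $h$ is a Hermitian metric on $\mH$. We regard it as a matrix function of determinant one relative to the first two of the left-invariant holomorphic fields
\[
\xi_1=\partial_x,\qquad \xi_2=\partial_y+x\partial_z,\qquad \xi_3=[\xi_1,\xi_2]=\partial_z.
\]
Any holomorphic contact transformation, followed by a rescaling, preserves the form \eqref{eq:normal} and acts naturally on the conformal class of $h$.

Give $V$ degree $1$, and give $Z$ and $a$ degree $2$. Jets and the symbol $O(l)$ refer to this grading. The contact vector field with a holomorphic Hamiltonian $H$ is $H\xi_3+(\xi_2H)\xi_1-(\xi_1H)\xi_2$. Up to sign, the traceless part of its action on $\mH$ is
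\[
\mD H=\begin{pmatrix}\frac12\Xi H&\xi_2^2H\\-\xi_1^2H&-\frac12\Xi H\end{pmatrix}, \qquad \Xi=\xi_1\xi_2+\xi_2\xi_1.
\]
Put $B_H=\mD H+(\mD H)^*$. If $h(0)=\id$ and $H$ is homogeneous of degree $l+2\ge3$, the flow of this field can be used to change $h$ by $B_H+O(l+1)$. The next lemma expresses the exactness of a Bernstein--Gelfand--Gelfand complex; we give a direct proof.

\begin{lemma}\label{l:BGG}
{\ }
\begin{enumerate}[label=\emph{(\alph*)},ref=\alph*]
\item \label{it:inj} The map $H\mapsto B_H$ is injective on homogeneous polynomials of degree at least $3$.
\item \label{it:exact} Let $B$ be a homogeneous polynomial of positive degree with values in traceless Hermitian matrices. If at each point of $N$ the $2$-jet of $B$ is that of some $B_H$, then $B=B_H$ for a homogeneous polynomial $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
The solutions of $\xi_1^2H=0$ are $H=f(y,z)+xu(y,z)$, and for them $\Xi H=f_z+2u_y+3xu_z$. If this also vanishes, then $H=f_0(y)-2zu'(y)+xu(y)$, and
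\begin{equation}\label{eq:last}
\xi_2^2H=f_0''-2zu'''-3xu''.
\end{equation}
So $\ker\mD=\Span(1,x,y,Z)$, which gives \eqref{it:inj}.

In \eqref{it:exact}, $B$ satisfies every linear differential equation of weighted order $2$ which all the $B_H$ satisfy. First, $\bar\xi_i\xi_jB=0$ for $i,j\in\{1,2\}$. As these fields generate the Lie algebra, $B$ is pluriharmonic. So $B=\beta+\beta^*$ with $\beta$ holomorphic and traceless. Let $\beta_1,\beta_2,\beta_3$ be the components of $\beta$ which correspond to $\xi_1^2H$, $\Xi H$, $\xi_2^2H$. They satisfy
\[
\xi_1^2\beta_2=(\Xi+4\xi_3)\beta_1,\qquad \xi_1^2\beta_3-\xi_2^2\beta_1=2\xi_3\beta_2,\qquad \xi_2^2\beta_2=(\Xi-4\xi_3)\beta_3.
\]
Subtracting some $\mD H$ we can make $\beta_1=0$. Then $\beta_2$ is affine in $x$, and by the formula for $\Xi H$ we can also make $\beta_2=0$. Now $\beta_3=\phi(y,z)+x\psi(y,z)$, with $\psi_z=0$ and $3\phi_z=2\psi_y$. Such a function has the form \eqref{eq:last}.
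\end{proof}

\subsection{Terms of degree two}
\label{ss:two}

\begin{proposition}\label{p:two}
Every point of $\mB$ is the origin of holomorphic contact coordinates in which $h=\id+O(3)$.
\end{proposition}
\begin{proof}
By a left translation and an element of $\mathrm{SL}(2,\bc)$ we move the point to the origin and make $h(0)=\id$. The possible terms of degree one form a real vector space of dimension $12$, and so do the Hamiltonians of degree three. By Lemma~\ref{l:BGG}\eqref{it:inj} we can remove these terms. The Hamiltonians $Zu(V)$, with $u$ quadratic, remove the terms linear in $Z,\bar Z$. So $h=\id+B+O(3)$, where $B$ is a real quadratic function of $V$.

\smallskip
\emph{The four-dimensional metric.} We first study the metric $\id+B$ on $\gv=\br^4$, to first order in $B$. The closed forms $\omega_1,\omega_2$ define complex structures $J_1,J_2$ orthogonal for this metric. Together with $J_3=J_1J_2$ they span $\Lambda^+$. Write $\nabla J_i=\frac12\sum_j\alpha_j\otimes[J_j,J_i]$, so that
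\[
\nabla J_1=\alpha_3\otimes J_2-\alpha_2\otimes J_3,\qquad \nabla J_2=\alpha_1\otimes J_3-\alpha_3\otimes J_1.
\]
Identifying $1$-forms with vectors, we can write $d\omega_1=d\omega_2=0$ as $J_2\alpha_3=J_3\alpha_2$ and $J_3\alpha_1=J_1\alpha_3$. Hence
\[
\alpha_j=\ve_jJ_jDV, \qquad (\ve_1,\ve_2,\ve_3)=(1,1,-1),
\]
for some $D\in\mathfrak{gl}(\gv)$. The $\Lambda^+$-component of the curvature $\bar R(U,U')$ is
\begin{equation}\label{eq:R+}
\tfrac12\sum\nolimits_jd\alpha_j(U,U')J_j=\tfrac12\sum\nolimits_j\ve_j\<(J_jD+D^tJ_j)U,U'\>J_j.
\end{equation}

We decompose a symmetric operator on $\gv$ as $\mu=\mu_0+\mu_1+\mu_2+\mu_3$. Here $\mu_0$ is a scalar, and for $j\ge1$ the operator $\mu_j$ commutes with $J_j$ and anticommutes with the other two structures. Write $D=D_0+\dots+D_3+D^++D^-$, with $D^\pm\in\Lambda^\pm$. Let $\rho$, $\bar s$ and $W^-$ be the Ricci operator, the scalar curvature and the anti-self-dual Weyl tensor of $\bar R$. Comparing \eqref{eq:R+} with the Singer--Thorpe decomposition, we obtain
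\begin{equation}\label{eq:ST}
\bar s=-8D_0,\qquad \rho_j=-2\ve_jD_j \quad (j=1,2,3),\qquad D^+\in\Span(J_1,J_2);
\end{equation}
the last relation is the symmetry of $\bar R$ on $\Lambda^+$. For a unit vector $V$ and $i=1,2$, we also get
\begin{equation}\label{eq:hol}
\bar K(V,J_iV)=\tfrac16\bar s+\<\rho_iV,V\>+W^-(V,J_iV,J_iV,V).
\end{equation}
The constant term here is $-D_0+\frac1{24}\bar s$. The three terms are spherical harmonics of degrees $0$, $2$ and $4$, and the last one vanishes identically only if $W^-=0$.

We claim that
\begin{equation}\label{eq:claim}
\text{if } D=0 \text{ and } W^-=0, \text{ then } B=B_H \text{ for a quartic } H(x,y).
\end{equation}
Indeed, in that case $\bar R=0$, so $B$ is the Lie derivative of the flat metric along a cubic vector field. The forms $\omega_1,\omega_2$ are parallel for both metrics, so this field preserves them. It is therefore a holomorphic Hamiltonian field.

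Now consider $H=cZ^2$, with $c \in \bc$. Then $B_H$ is quadratic in $V$ and $\mathrm{SU}(2)$-invariant, and it has nonzero weight under $V\mapsto e^{it}V$. So for $B=B_H$ we have $W^-=0$ and $D=D^+$. By \eqref{eq:claim} and Lemma~\ref{l:BGG}\eqref{it:inj}, the map $c\mapsto D^+\in\Span(J_1,J_2)$ is injective, hence onto. So we may assume that $D^+=0$ for our $B$. By \eqref{eq:claim}, it remains to prove that $D=0$ and $W^-=0$.

\smallskip
\emph{The linear conditions.} Pull back $g$ by the dilations $(V,Z,a)\mapsto(t^{1/2}V,tZ,ta)$. We get metrics $g_t=g^0+t\dot g+o(t)$, with smooth convergence on compact subsets of $\mS$ as $t\to0$. Here $\dot g=a^{-1}B+ak_0$, where $k_0$ is left-invariant. All the $g_t$ are locally isometric to $M$. So $\dot g$ satisfies the linearised Einstein equation, and $\dot K=0$ on special planes by Lemma~\ref{l:special}.

The latter condition holds separately for the part of $\dot g$ which is odd under $V\mapsto-V$. So $k_0(\gv,\gz)=0$, by Lemma~\ref{l:inv}. The surfaces used for \eqref{eq:vert} give $k_0(\gz,\gz)=0$. Thus first variations can be computed from the metric
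\[
a^{-2}da^2+a^{-1}(\id+B-a\mu)+a^{-2}|\eta|^2,
\]
where $\mu$ is a constant symmetric operator on $\gv$. We work to first order in $(B,\mu)$.

Let $X_0=A$, and let $X_1,X_2$ be the unit vector fields dual to $\eta_1/a,\eta_2/a$. For $U\in\mH$ we have $\nabla_UX_\alpha=-L_\alpha U$, where in an orthonormal frame of $\mH$ parallel along $A$,
\[
L_0=\tfrac12(\id+a\mu),\qquad L_i=\tfrac12J_i+\tfrac14a(\mu J_i+J_i\mu), \quad i=1,2.
\]
Put $G_{\alpha\beta}U=R(X_\alpha,U)X_\beta$. Using $\nabla_{X_i}X_j=\delta_{ij}A$ and $\nabla_{X_i}A=-X_i$, we find
\begin{equation}\label{eq:G}
G_{00}=L_0^2-a\partial_aL_0,\qquad G_{i0}=G_{0i}^t=L_iL_0-L_i,\qquad G_{ij}=L_iL_j+\delta_{ij}L_0.
\end{equation}
From now on we compute at the point $(0,0,1)$. For orthonormal $U,V\in\mH$, the formulas of O'Neill and Gauss give
\begin{equation}\label{eq:KUV}
K(U,V)=\bar K(U,V)-3\sum_{i=1,2}\<L_iU,V\>^2-\<L_0U,U\>\<L_0V,V\>+\<L_0U,V\>^2.
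\end{equation}
So $\Ric|_\mH=\rho+2L_1^2+2L_2^2-(\Tr L_0+2)L_0+a\partial_aL_0$, and the Einstein equation reads
\begin{equation}\label{eq:Ein}
\rho=\tfrac92\mu_0+\tfrac52(\mu_1+\mu_2)+\tfrac32\mu_3.
\end{equation}
The planes $\Span(V,J_iV)$, $i=1,2$, are special, so \eqref{eq:KUV} gives $\bar K(V,J_iV)=2\mu_0+2\<\mu_iV,V\>$. On the other hand, by \eqref{eq:hol} and \eqref{eq:Ein},
\[
\bar K(V,J_iV)=3\mu_0+\tfrac52\<\mu_iV,V\>+W^-(V,J_iV,J_iV,V).
\]
Hence $W^-=0$ and $\mu=\mu_3$. By \eqref{eq:ST} and \eqref{eq:Ein}, we then have $D=\frac34\mu+D^-$.

\smallskip
\emph{The quadratic condition.} Let $V\in\gv$ be a unit vector. Denote by $\dot R_V$ and $\dot R'_V$ the first variations of $R_V$ and $R'_V$, and recall that $(R^0)'_V=0$. The polynomial $f(\lambda)=\lambda^3+\frac{15}8\lambda^2+\frac34\lambda$ has critical points $-\frac14$ and $-1$, at which $f''=\frac94$ and $f''=-\frac94$ respectively. By \eqref{eq:Ledger}, the quantity $32\Tr f(R_V)-9\|R'_V\|^2$ is the same for all the $g_t$.

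The function $\Tr f$ is critical at $R_V^0$, and its Hessian there involves only the two diagonal blocks. The block of $\dot R_V$ on the $(-1)$-eigenspace vanishes, as $\dot K=0$ on special planes. So the terms of order $t^2$ give
\begin{equation}\label{eq:quad}
\|\dot R'_V\|^2=4\|E\|^2,
\end{equation}
where $E$ is the block of $\dot R_V$ on the $(-\frac14)$-eigenspace $\Span(A,X_1,X_2,J_3V)$.

Write $\mu V=m_0V+m_1J_1V+m_2J_2V$ and $D^-V=d_1J_1V+d_2J_2V+d_3J_3V$. We now have $L_i=\frac12J_i$, and \eqref{eq:G} becomes
\[
G_{00}=\tfrac14\id,\quad G_{ii}=\tfrac14\id+\tfrac12\mu,\quad G_{12}=\tfrac14J_3,\quad G_{i0}=\tfrac14J_i(\mu-\id),\quad G_{0i}=\tfrac14J_i(\mu+\id).
\]
By \eqref{eq:R+}, the Weyl tensor of $\bar R$ vanishes. So \eqref{eq:KUV} gives $\<\dot R_VU,U'\>=\frac12\<(\mu+m_0\id)U,U'\>$ for $U,U'\in\gv\cap V^\perp$. Also $\<R_VX_\alpha,X_\beta\>=-\<G_{\alpha\beta}V,V\>$. The reflection $V \mapsto -V$ is an isometry fixing our point. So $\dot R_V$ preserves $\gv$ and $\gv^\perp$, while $\dot R'_V$ interchanges them. The nonzero entries of $E$ are therefore
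\[
E(X_i,X_i)=-\tfrac12m_0,\qquad E(A,X_i)=\tfrac14m_i,\qquad E(J_3V,J_3V)=m_0,
\]
and $4\|E\|^2=6m_0^2+\frac12(m_1^2+m_2^2)$.

To find $\dot R'_V$, extend $V$ and $U\in\gv\cap V^\perp$ to sections of $\mH$ whose covariant derivatives have no $\mH$-component at our point. Then $\nabla_VU=\sum_\beta\<L_\beta V,U\>X_\beta$, and
\begin{align*}
\<R'_VX_\alpha,U\>={}&V\bigl(R(X_\alpha,V,V,U)\bigr)+R(L_\alpha V,V,V,U)\\
&-\<L_0V,V\>\<(2G_{\alpha0}-G_{0\alpha})V,U\>+\sum\nolimits_\beta\<L_\beta V,U\>\<G_{\alpha\beta}V,V\>.
\end{align*}
By the Codazzi equation, $R(A,V,V,U)=0$ and $R(X_i,V,V,U)=\frac12\<(\nabla_VJ_i)V,U\>$ along $\{a=1\}$. Moreover, $V(\alpha_j(V))=-\ve_j\<DV,J_jV\>$. For $\alpha=1$, the first variations of the four terms are thus the inner products of $U$ with
\[
\tfrac12d_3J_2V+(\tfrac12d_2+\tfrac38m_2)J_3V,\quad -\tfrac14m_2J_3V,\quad \tfrac14m_0J_1V-\tfrac18m_2J_3V,\quad \tfrac14m_0J_1V.
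\]
The case $\alpha=2$ is similar, and for $\alpha=0$ only the second term contributes. We obtain
\begin{gather*}
\dot R'_VX_1=\tfrac12(m_0J_1V+d_3J_2V+d_2J_3V),\qquad \dot R'_VX_2=\tfrac12(m_0J_2V-d_3J_1V-d_1J_3V),\\
\dot R'_VA=-\tfrac12(m_1J_1V+m_2J_2V).
\end{gather*}
As $\|\dot R'_V\|^2=2\sum_\alpha\|\dot R'_VX_\alpha\|^2$, equation \eqref{eq:quad} becomes
\[
d_1^2+d_2^2+2d_3^2=10\,m_0^2.
\]
This holds for every unit vector $V$. Since $\mu$ is traceless, we can choose $V$ with $m_0=0$. Then $D^-V=0$, and so $D^-=0$, because a nonzero element of $\Lambda^-$ is invertible. But then $m_0=\<\mu V,V\>=0$ for all $V$. Hence $\mu=0$ and $D=0$, as required.
\end{proof}

\subsection{Terms of higher degree}
\label{ss:higher}

The set $\mathcal O$ of $2$-jets at the origin which are contact equivalent to the jet of $\id$ is an orbit of a real algebraic group. So it is an embedded submanifold of the jet space. Its tangent space at $\id$ consists of the $2$-jets of the $B_H$. By Proposition~\ref{p:two}, the $2$-jet of $h$ at any point, translated to the origin, lies in $\mathcal O$.

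Fix $b\in\mB$. We claim that for every $l$ there are contact coordinates centred at $b$ in which $h=\id+O(l)$. Suppose $h=\id+B+O(l+1)$, where $B$ is homogeneous of degree $l\ge3$. The dilated functions $\id+t^{l/2}B+o(t^{l/2})$ also have all their $2$-jets in $\mathcal O$. So the $2$-jet of $B$ at any point of $N$ is tangent to $\mathcal O$. By Lemma~\ref{l:BGG}\eqref{it:exact} we have $B=B_H$, and this term can be removed. The claim follows by induction.

In such coordinates, we claim that $g=g^0+O(l)$. If not, let $\dot g$ be the lowest homogeneous part of $g-g^0$. It has degree less than $l$, so by \eqref{eq:normal} its components are divisible by $a$. As before, $\dot g$ satisfies the linearised Einstein equation, and $\dot K=0$ on special planes. These conditions are linear and $N$-invariant. Differentiating $\dot g$ repeatedly along the action of $N$, we arrive at a nonzero solution $a^wk_0$, with $k_0$ left-invariant and $w\ge1$. By Lemma~\ref{l:inv}, $w=1$ and $k_0$ is supported on $\gv$. But then \eqref{eq:Ein} with $B=0$ gives $k_0=0$, a contradiction.

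Consider the geodesic $\{b\}\times(0,a_0)$ of the original collar. In each of the new coordinate systems, it satisfies $\|V\|^2+\|Z\|=O(a)$. So along it, every polynomial invariant of $R$ differs from that of $R^0$ by $O(a^{l/2})$, for all $l$. The difference is a convergent power series in $a^{1/d}$, and hence is zero. As $b$ is arbitrary and $M$ is analytic, $M$ is curvature homogeneous, with the curvature tensor of $\mS^7$. By Theorem~\ref{th:ch}, $M$ is isometric to $\mS^7$. \qed

\begin{remark}\label{rem:limit}
The first step in the proof of Proposition~\ref{p:two} is special to dimension $7$. For the complex Heisenberg groups with $\dim\gv\ge8$, there are more terms of degree one in $h$ than there are Hamiltonians of degree three. Our arguments do not exclude the remaining terms, and so they leave the homogeneity question open in dimension $11$, for example.
\end{remark}

\end{document}
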